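\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ym}{\mathcal{YM}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\pr}{\operatorname{pr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title{An $h$-principle for flat connections that bound three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular families of flat connections on a three-manifold restrict to Lagrangian immersions into the character variety of its boundary. The closure of the set of these immersions is determined, for every compact simply connected simple Lie group. The only obstructions are a symplectic area and conditions from homotopy theory, and the Reidemeister torsion is unconstrained. The main step is that Hamiltonian isotopies of the character variety are approximated by rational homology cylinders. As an application, every probability measure on the character variety, including the normalized Yang-Mills measure, is a limit of torsion measures of hyperbolic three-manifolds.
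\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a closed oriented surface of genus $g>1$, and let $G$ be a compact, simply connected, simple Lie group. The smooth part of the character variety $X(F)$ is symplectic \cite{AB,Go1}, and its volume form is the classical Yang-Mills measure \cite{Wi2}. For $G=SU(2)$, Bullock, Frohman and Kania-Bartoszynska deformed this measure to a trace on the Kauffman bracket skein algebra \cite{BFK}. Frohman and Kania-Bartoszynska wrote that trace as a shadow state sum, and proposed using such sums to study the Reidemeister torsion of representations of three-manifold groups \cite{FK}.

A three-manifold $M$ with boundary $F$ has its own character variety. Where this is cut out transversally, it immerses in $X(F)$ as a Lagrangian, and the torsion equips it with a measure. These are the data from which the semiclassical limit of the Chern-Simons state of $M$ is expected to be built \cite{Wi1,JW}. It is natural to ask which Lagrangians, and which measures, arise in this way. They are semialgebraic, there are countably many of them, and they obey arithmetic constraints coming from $K_2$ \cite{CCGLS}. So the geometric question is to find their closure. One closed condition is well known: the Chern-Simons functional forces certain symplectic areas to be integers \cite{He,Fr}.

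In this paper we find the closure. Theorem \ref{main} says that a Lagrangian immersion of a compact manifold is a limit of regular boundary values if and only if it has a \emph{formal filling}. This consists of a homotopy of maps and of Lagrangian subbundles which sweeps out zero area. It is not required to solve any differential equation. When a formal filling exists, the three-manifolds can be taken hyperbolic, and their normalized torsion measures can be made to converge to any prescribed positive smooth density. For instance, every Lagrangian disk is a limit of boundary values.

The proof rests on a statement about cobordisms from $F$ to itself. Theorem \ref{ham} says that every Hamiltonian isotopy supported on the dense representations, and having a certain unavoidable symmetry, is approximated by rational homology cylinders. The approximation is global. In the character variety of each cylinder, the whole component of the trivial representation is the graph of a homeomorphism of $X(F)$.

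The closest earlier results concern holonomy perturbations of the flatness equation. Herald and Kirk showed that a perturbation along a simple curve induces Goldman's twist flow \cite{HK,Go2}. Zentner approximated area-preserving isotopies of the pillowcase by perturbations \cite{Ze}. Daemi and Scaduto recently did the same for Hamiltonian diffeomorphisms of smooth $SU(2)$-character varieties of punctured surfaces \cite{DS}. In these results the manifold is a product and the equation is changed. Here the connections are flat, and it is the manifold that changes. There is also a nilpotent precedent. Garoufalidis and Levine realized the boundary-preserving automorphisms of free nilpotent groups by homology cylinders \cite{GL}, and Kuno and Massuyeau compared surgery on a knot with a generalized Dehn twist \cite{KuM}. Kapovich and Millson proved that singularities of character varieties of three-manifolds are universal \cite{KM}. Our use of extra handles is modeled on the theory of generating families \cite{Gi,La}.

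The mechanism is that surgery with a large integer coefficient $n$ along a knot acts like a Hamiltonian flow for time $1/n$, provided the holonomy of the knot stays near the identity. Thom's almost laws \cite{Th} supply such knots. The meridians created by these surgeries supply enough further knots to generate all the Hamiltonians we need.

The results have limits. They control certain components of the character variety of $M$ and say nothing about the others. They do not treat families that fail to be regular. They also concern only the classical value of the quantum parameter.

Section \ref{prelim} fixes notation and describes the torsion measure. Section \ref{cyl} approximates Hamiltonian isotopies, and section \ref{tor} shows that the torsion of a cylinder can be prescribed. The $h$-principle is proved in section \ref{bound}. The last section gives examples and an application to integrals of Wilson loops.

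\section{Character varieties of surfaces and three-manifolds}\label{prelim}

\subsection{Preliminaries}
Denote the center of $G$ by $Z$, its dimension by $d$, and its Lie algebra by $\fg$. Give $\fg$ a negative multiple of the Killing form. Three-manifolds are compact, connected and oriented.

For a connected space $Y$, put $R(Y)=\Hom(\pi_1Y,G)$ and $X(Y)=R(Y)/G$. Write $H^*(Y;\rho)$ for cohomology with coefficients in $\fg$ twisted by $\Ad\rho$. The velocity of a path of representations is the cocycle $\gamma\mapsto\dot\rho(\gamma)\rho(\gamma)^{-1}$. If $Y$ is the two-complex of a presentation, then $R(Y)=r^{-1}(1)$, where $r:G^k\to G^l$ is given by the relators. The derivative of $r$ at $\rho$ is the coboundary map. Hence $r$ is a submersion at $\rho$ exactly when $H^2(Y;\rho)=0$.

A representation is \emph{irreducible} if its centralizer is $Z$, and \emph{dense} if its image is dense. The irreducible classes form a connected dense subset $X^*(F)$ of $X(F)$, see \cite{Ra}. It is a manifold of dimension $2(g-1)d$, with symplectic form \cite{Go1}
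\[\omega(z,z')=\langle z\cup z',[F]\rangle .\]
The dense classes form an open subset $X^\circ(F)$, since generating a dense subgroup of $G$ is an open condition \cite{Ge}. The compact group
\[\Gamma=\Hom(\pi_1F,Z)\rtimes\Aut(G)\]
acts on $R(F)$, and it acts freely on the dense representations. It acts on $X^\circ(F)$ symplectically, through a finite quotient that acts freely.

Let $M$ have boundary $F$. Call $\rho\in R(M)$ \emph{regular} if it is irreducible on $F$ and $H^2(M;\rho)=0$. The regular classes form a manifold $X^{reg}(M)$, which is open in $X(M)$. By Poincar\'e duality, restriction
\[\res:X^{reg}(M)\to X^*(F)\]
is a Lagrangian immersion.

Choose a Heegaard splitting $M=H\cup_\Sigma W$, with $H$ a handlebody and $W$ a compression body from $\Sigma$ to $F$. The classes that extend over $H$ form a Lagrangian submanifold $\Lambda\subset X^*(\Sigma)$. The classes that extend over $W$ and are irreducible on $F$ form a coisotropic submanifold $C\subset X^*(\Sigma)$. Restriction $\pr:C\to X^*(F)$ is a fiber bundle, and $\omega|_C=\pr^*\omega$. The points of $\Lambda\cap C$ are the classes of representations of $\pi_1M$ that are irreducible on $F$. By the Mayer-Vietoris sequence, the regular ones are the transverse intersections.

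We recall the integrality of areas \cite{He,Fr}.

\begin{prop}\label{area}
There is a constant $\kappa>0$ with the following property. If loops $c_0,c_1$ in $X^*(F)$ lift to $X^{reg}(M_0)$ and $X^{reg}(M_1)$, then every annulus joining them in $X^*(F)$ has area in $\kappa\mathbb{Z}$.
\end{prop}

Indeed, the families of flat connections give a $G/Z$-bundle on the closed four-manifold $(M_0\times S^1)\cup(F\times S^1\times I)\cup(-M_1\times S^1)$. By Chern-Weil theory, the area is a fixed multiple of the Pontryagin number of its adjoint bundle.

\subsection{Yang-Mills and torsion measures}
Where $r:G^k\to G^l$ is a submersion, $\delta(r(x))\,dx$ is a smooth positive density on $R(Y)$. Here $dx$ is Haar measure and $\delta$ is the delta function at the identity. This density is a Reidemeister torsion, so it is invariant under simple homotopy equivalences of two-complexes; see \cite{Wi2,BN}. We call it, and its push-forward to $X(Y)$, the \emph{torsion measure}.

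For $Y=F$ it is a multiple of the symplectic volume. When $G=SU(2)$, expanding $\delta$ in characters gives the series that defines $\ym$ at $t=-1$ in \cite{BFK,FK}. For a three-manifold with nonempty boundary, we apply the definition to a spine.

\subsection{Surgery}\label{surg}
Let $Y$ be a three-manifold with nonempty boundary. Let $K\subset Y$ be a framed knot with exterior $E$, meridian $\mu$ and longitude $\lambda$. Write $Y_n$ for the filling of $E$ along $\mu^n\lambda$.

Remove from $E$ a neighborhood of an arc joining the torus to $\partial Y$, and call the result $E_0$. Attaching a two-handle to $E_0$ along $[\mu,\lambda]$ gives $E$. Attaching one along $\mu$ gives $Y$, and attaching one along $\mu^n\lambda$ gives $Y_n$. So if $r$ is the relator map of a spine of $E_0$, then $(r,\mu)$ and $(r,\mu^n\lambda)$ are relator maps for $Y$ and $Y_n$.

\begin{lemma}\label{null}
Suppose that $K$ is null-homotopic, and that $H^2(Y;\rho)=0$ for all $\rho$ in a compact set $\mathcal{K}\subset R(Y)$. For large $|n|$, sending $\mu$ to $1$ identifies a neighborhood of $\mathcal{K}$ with an open subset of $R(Y_n)$ on which $H^2$ vanishes. This identification preserves boundary values. It multiplies the torsion measure by $|\det(n+\ell)|^{-1}$, where $\ell$ is a smooth $\End(\fg)$-valued function that does not depend on $n$.
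\end{lemma}

\proof
The map $(r,\mu)$ is a submersion near $\mathcal{K}$, and $\lambda=1$ on its zero set $R(Y)$. Thus $d\lambda=\ell\,d\mu+\ell'\,dr$ along $R(Y)$, and
\[d(\mu^n\lambda)=(n+\ell)\,d\mu+\ell'\,dr .\]
For large $|n|$, the map $(r,\mu^n\lambda)$ is therefore a submersion near $\mathcal{K}$. Its zero set contains $R(Y)$ and has the same dimension, so the two sets agree locally. The displayed formula gives the Jacobian.
\endproof

Suppose that every component of $\partial Y$ has genus greater than $1$. By Myers \cite{My}, there is a null-homotopic knot whose exterior is hyperbolic, with one cusp and with geodesic boundary. Then $Y_n$ is hyperbolic with geodesic boundary for large $n$ \cite{Thu}. Moreover $n^{-d}\det(n+\ell)\to1$. So Lemma \ref{null} lets us make a manifold hyperbolic while keeping a compact regular family exactly, and changing its normalized torsion measure as little as we like. From now on, hyperbolic means hyperbolic with geodesic boundary.

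\section{Approximating Hamiltonian isotopies by cylinders}\label{cyl}

Let $F_0$ be $F$ with an open disk $D$ removed, based at a boundary point. Put $\pi=\pi_1F_0$ and $R=R(F_0)=G^{2g}$. Let $R^\circ\subset R$ be the set of dense representations. The group $\Gamma$ acts on $R$, freely on $R^\circ$, and $R(F)$ is the subset of $R$ on which the boundary loop is trivial.

A \emph{cylinder} is a three-manifold $N$ whose boundary is identified with $\partial(F_0\times I)$. Write $F_-$ and $F_+$ for its bottom and top. Let $R_0(N)$ be the component of the trivial representation in $R(N)$. We say that $N$ is \emph{regular} if
\[H^1(N,F_-;\rho)=0\quad\text{for all }\rho\in R_0(N).\]

The manifold $N$ is obtained from $F_-\times I$ by attaching equally many one-handles and two-handles. Regularity says that the derivative of the new relators with respect to the new generators is invertible along $R_0(N)$. Hence all of $H^*(N,F_-;\rho)$ vanishes, and restriction to $F_-$ is a local diffeomorphism $R_0(N)\to R$. Since $R_0(N)$ is compact and connected and $R$ is simply connected, it is a diffeomorphism. Denote its inverse by $\sigma_N$. By duality, the same holds for $F_+$. Following $\sigma_N$ by restriction to $F_+$ gives a conjugation-equivariant diffeomorphism
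\[\Phi_N:R\to R\]
that preserves the holonomy of the boundary loop.

Stacking regular cylinders gives a regular cylinder and composes these maps. The mirror image $\bar N$ gives $\Phi_N^{-1}$. So the maps $\Phi_N$ form a subgroup $\mathcal{H}\subset\Diff(R)$.

Put $\hat N=N\cup(D\times I)$. This is a cobordism from $F$ to itself. Taking $\rho$ trivial shows that it is a rational homology cylinder. The space $R(F)$ is connected, so the component of the trivial class in $X(\hat N)$ is the graph of the map induced by $\Phi_N$ on $X(F)$. We use the same name for this induced map.

\begin{theorem}\label{ham}
Let $\phi$ be the time-one map of a time-dependent, $\Gamma$-invariant Hamiltonian with compact support in $X^\circ(F)$, extended by the identity to $X(F)$. There are regular cylinders $N_i$, with $\hat N_i$ hyperbolic, such that $\Phi_{N_i}\to\phi$ uniformly on $X(F)$, and in the $C^\infty$ topology on compact subsets of $X^*(F)$.
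\end{theorem}

We work on the compact manifold $R$, where there are no singular points, and divide the proof into several lemmas.

A conjugation-invariant function $h\in C^\infty(R)$ has a vector field $V_h$. Its value at $\rho$ is the unique class in $H^1(F_0,\partial F_0;\rho)\subset T_\rho R$ with
\begin{equation}\label{field}
\langle V_h\cup v,[F_0]\rangle=dh(v)\quad\text{for all }v\in T_\rho R .
\end{equation}
It is the image of $dh$ under the smooth bundle map $T^*R\to TR$ given by Poincar\'e-Lefschetz duality for $F_0$, relative to two complementary boundary arcs that end at the base point. So $V_h$ is smooth, and it depends linearly and continuously on $h$. It is tangent to $R(F)$, and it projects to the Hamiltonian field of $h$ on $X^*(F)$.

Let $\mathcal{L}$ be the set of invariant functions $h$ for which the whole flow of $V_h$ lies in the $C^\infty$ closure of $\mathcal{H}$. Recall the convergence of Euler's method: if $\Psi_t$ is a smooth path in $\Diff(R)$ starting at the identity with velocity $V$, then
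\begin{equation}\label{euler}
(\Psi_{1/n})^{k_n}\to\exp(sV)\quad\text{whenever }k_n/n\to s .
\end{equation}
Applying this to a product of two flows shows that $\mathcal{L}$ is closed under addition. Thus $\mathcal{L}$ is a closed linear subspace of $C^\infty(R)$.

Call a regular cylinder \emph{neutral} if $\Phi_N$ is the identity. A \emph{holonomy function} is a map $R\to G$ of the form $\rho\mapsto\sigma_N(\rho)(\gamma)$, with $N$ regular and $\gamma\in\pi_1N$. Replacing $N$ by $N\cup\bar N$, we may always assume that $N$ is neutral. Stacking neutral cylinders then shows that the holonomy functions form a group under pointwise multiplication. This group contains the word maps $\rho\mapsto\rho(w)$, for $w\in\pi$.

Fix a small open ball $B$ about $1\in G$. We choose it so that $\log$ is a diffeomorphism on it, and so that its translates by distinct elements of $Z$ are disjoint.

\begin{lemma}\label{step}
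Let $u$ be a holonomy function with values in $B$, and put $\xi=\log u$. Then $|\xi|^2\in\mathcal{L}$. Moreover, there are holonomy functions $v_n$ with $n\log v_n\to-\xi$ in the $C^\infty$ topology.
\end{lemma}

\proof
Realize $u$ as the holonomy of the longitude of a framed knot $K$ in a neutral cylinder $N$. Form $E_0$ as in section \ref{surg}, using an arc that ends on $F_+$. Relative to $F_-$, it has $k+1$ generators $y$ and $k$ relators $r$, for some $k$. For $\rho\in R$ and small real $t$, consider the equations
\begin{equation}\label{eqs}
r(\rho,y)=1,\qquad \mu(\rho,y)=\exp\bigl(-t\log\lambda(\rho,y)\bigr).
\end{equation}
At $t=0$ these are the relations of $N$. They have the solution $\sigma_N(\rho)$, and their $y$-derivative there is invertible. By the implicit function theorem and the compactness of $R$, they have a locally unique solution $\sigma_t(\rho)$ for $|t|<t_0$, smooth in $t$ and $\rho$. It is trivial when $\rho$ is trivial.

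The second equation forces $\mu$ and $\lambda$ to commute, so $\sigma_t(\rho)$ is a representation of $\pi_1E$. Let $\Psi_t(\rho)$ be its restriction to $F_+$. Then $\Psi_t$ is a smooth path in $\Diff(R)$ starting at the identity.

Take $t=1/n$. Near the solution, the second equation is equivalent to $\mu^n\lambda=1$, and the equivalence is given by the $n$th power map, which is a diffeomorphism near $\mu$. So $\sigma_{1/n}(R)$ is open in $R(N_n)$, and the derivative of the relators of $N_n$ is invertible along it. It is also compact and connected, and it contains the trivial representation. Hence $N_n$ is regular and $\Phi_{N_n}=\Psi_{1/n}$. The holonomy function $v_n$ of $\mu$ in $N_n$ has the stated limit.

It remains to find the velocity of $\Psi_t$. Let $z$ be the derivative of $\sigma_t(\rho)$ at $t=0$. It is a cocycle on $E$ that vanishes on $A=F_-\cup(\partial F_0\times I)$, and $z(\mu)=-\xi$. For $v\in T_\rho R$, let $z'=d\sigma_N(v)$. Then $z'(\mu)=0$, and $z'$ restricts to $v$ on $F_+$ because $N$ is neutral.

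The class $z\cup z'\in H^2(E,A;\mathbb{R})$ vanishes on the fundamental class of $(\partial E,A)$, which consists of $F_+$ and the torus. Its value on the torus is, up to sign,
\[\langle z(\mu),z'(\lambda)\rangle-\langle z(\lambda),\Ad(u)z'(\mu)\rangle=-\langle\xi,z'(\lambda)\rangle=-dh(v),\]
where $h=\frac12|\xi|^2$. Comparing with (\ref{field}) shows that the velocity of $\Psi_t$ is $\pm V_h$. Now (\ref{euler}) gives $h\in\mathcal{L}$.
\endproof

Let $\mathcal{A}$ be the real span of the maps $R\to\End(\fg)$ given by $\rho\mapsto\Ad\rho(w)$, for $w\in\pi$. It is an algebra, and it is closed under transposition.

\begin{lemma}\label{quad}
For each $\rho\in R^\circ$ there is a smooth $\Gamma$-equivariant map $\xi:R\to\fg$, with $\xi(\rho)\neq0$, such that $\langle\xi,a\xi\rangle\in\mathcal{L}$ for all $a\in\mathcal{A}$.
\end{lemma}

Here $\Gamma$ acts on $\fg$ through $\Aut(G)$.

\proof
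Thom \cite{Th} proved that for every $m$ and $\epsilon>0$ there is a nontrivial word in two letters whose values on $U(m)\times U(m)$ all lie within $\epsilon$ of the identity. Hence there is a nontrivial word $w_0$ with $w_0(G\times G)\subset B$. By the Tits alternative \cite{Ti}, there are $\alpha,\beta\in\pi$ such that $\rho(\alpha)$ and $\rho(\beta)$ generate a free group of rank two.

Let $u$ be the word map of $w_0(\alpha,\beta)$, and put $\xi=\log u$. Then $\xi(\rho)\ne0$. A central character multiplies $u$ by an element of $Z$, and this element is trivial by the choice of $B$. So $\xi$ is equivariant.

Take $v_n$ from Lemma \ref{step}, and let $w\in\pi$. For large $n$, the holonomy function $u_n=v_n\,w\,v_n\,w^{-1}$ has values in $B$. Lemma \ref{step} gives $|\log u_n|^2\in\mathcal{L}$, and
\[n^2|\log u_n|^2\longrightarrow|\xi+\Ad(w)\xi|^2=2|\xi|^2+2\langle\xi,\Ad(w)\xi\rangle .\]
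Since $\mathcal{L}$ is closed and contains $|\xi|^2$, it contains $\langle\xi,\Ad(w)\xi\rangle$.
\endproof

Let $\mathcal{T}\subset C^\infty(R)$ be the algebra generated by the functions $\tr a$, for $a\in\mathcal{A}$. Let $\mathcal{D}$ be the space of smooth $\Gamma$-invariant functions with compact support in $R^\circ$.

\begin{lemma}\label{capelli}
For each $\rho\in R^\circ$ there is $j\in\mathcal{A}$ with $j(\rho)=\mathrm{Id}$ and $\mathcal{T}j\subset\mathcal{A}$.
\end{lemma}

\proof
Put $m=d^2$. Let $J\subset\mathcal{A}$ be the span of the values on $\mathcal{A}$ of the Capelli polynomial
\[c(x;y)=\sum_{s\in S_m}\operatorname{sgn}(s)\,y_0x_{s(1)}y_1\cdots x_{s(m)}y_m .\]
This is a two-sided ideal. The polynomial is alternating in $m=\dim\End(\fg)$ variables, and left multiplication by $a$ on $\End(\fg)$ has trace $d\cdot\tr a$. Therefore
\[\sum_i c(x_1,\dots,ax_i,\dots,x_m;y)=d\cdot\tr(a)\,c(x;y),\]
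and so $\mathcal{T}J\subset J$.

By Burnside's theorem, the values of $\mathcal{A}$ at $\rho$ fill $\End(\fg)$. The polynomial $c$ is not an identity of $d\times d$ matrices \cite{Ro}. So the values of $J$ at $\rho$ form a nonzero ideal, which must contain $\mathrm{Id}$.
\endproof

\begin{lemma}\label{dense}
Let $\mathcal{S}\subset C^\infty(R)$ be a closed subspace. Suppose that for each $\rho\in R^\circ$ there is a smooth $\Gamma$-invariant function $P\geq0$ with $P(\rho)>0$ and $\mathcal{T}P\subset\mathcal{S}$. Then $\mathcal{D}\subset\mathcal{S}$.
\end{lemma}

\proof
We first show that $\mathcal{D}$ lies in the closure of $\mathcal{T}$. The algebra $\mathcal{T}$ is finitely generated \cite{Pr}. Let $\theta:R\to\mathbb{R}^m$ be given by a set of generators, and let $\rho\in R^\circ$.

Suppose that $\theta(\rho')=\theta(\rho)$. Then $\Ad\rho$ and $\Ad\rho'$ are conjugate by a linear automorphism of $\fg$. Since $\rho$ is dense, this automorphism normalizes $\Ad(G)$, and so induces an automorphism of $G$. It follows that $\rho'\in\Gamma\rho$.

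Suppose next that $d\theta$ kills a cocycle $z$ at $\rho$. Let $A+\epsilon A'$ be the corresponding first order deformation of the surjection $A:\mathbb{R}[\pi]\to\End(\fg)$. Then $\tr A'=0$. If $A(x)=0$, then $\tr(A'(x)A(y))=\tr A'(xy)=0$ for all $y$, and so $A'(x)=0$. Thus $A'$ descends to a derivation of $\End(\fg)$, which is inner. This says that $\operatorname{ad}z$ is a coboundary. Since $\operatorname{ad}\fg$ is an invariant summand of $\End(\fg)$, the cocycle $z$ is a coboundary too.

So $\theta$ induces a proper embedding of the manifold $R^\circ/\Gamma$ into the open set $\mathbb{R}^m\setminus\theta(R\setminus R^\circ)$. Every $h\in\mathcal{D}$ is therefore the composite of $\theta$ with a smooth function on $\mathbb{R}^m$. Approximating that function by polynomials proves the claim.

Now let $h\in\mathcal{D}$. A finite sum $P$ of the given functions is positive on the support of $h$. Then $h/P\in\mathcal{D}$, so $h$ lies in the closure of $\mathcal{T}P$.
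\endproof

\begin{proof}[Proof of Theorem \ref{ham}]
Given $\rho\in R^\circ$, take $\xi$ and $j$ from Lemmas \ref{quad} and \ref{capelli}. The function $P=|j\xi|^2$ is $\Gamma$-invariant and positive at $\rho$. For $h\in\mathcal{T}$ we have
\[hP=\langle\xi,j^T(hj)\xi\rangle\in\mathcal{L}.\]
By Lemma \ref{dense}, $\mathcal{D}\subset\mathcal{L}$.

The dense representations of $\pi_1F$ form a closed invariant submanifold of $R^\circ$. So the Hamiltonian of $\phi$ extends to a smooth path $h_t$ in $\mathcal{D}$. The time-one map of $V_{h_t}$ is a limit of products of flows of the individual fields $V_{h_t}$. It is therefore a limit of elements $\Phi_{N_i}$ of $\mathcal{H}$. Passing to $X(F)$ gives the stated convergence.

Finally, choose a null-homotopic knot in $\hat N_i$ with hyperbolic exterior. After an isotopy, which may push fingers across $D\times I$, it lies in $N_i$ and is null-homotopic there. Apply Lemma \ref{null} with $\mathcal{K}=R_0(N_i)$. This makes $\hat N_i$ hyperbolic, and it preserves both regularity and $\Phi_{N_i}$.
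\end{proof}

\begin{remark}
The symmetry under $\Gamma$ cannot be dropped.
\end{remark}
The group $\Aut(G)$ preserves $R_0(N)$. If $\varepsilon\in\Hom(\pi,Z)$, then $\sigma_N(\varepsilon)$ is fixed by conjugation and so is central. Multiplication by it then preserves $R_0(N)$ as well. Hence every $\Phi_N$ normalizes $\Gamma$.

\section{The torsion of a cylinder}\label{tor}

Let $N$ be a regular cylinder, and let $\tau_N:R\to(0,\infty)$ be the absolute value of the Jacobian of its relators with respect to its new generators. The torsion measure on $R_0(N)\cong R$ is $\tau_N^{-1}$ times Haar measure. On the corresponding component for $\hat N$, it is $\tau_N^{-1}$ times the Yang-Mills measure. For neutral cylinders, $\tau_N$ is multiplicative under stacking.

\begin{theorem}\label{torsion}
For every $h\in\mathcal{D}$ there are neutral cylinders $N_i$ and constants $c_i$ such that $\log\tau_{N_i}-c_i\to h$ in $C^\infty(R)$.
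\end{theorem}

\proof
Let $\mathcal{S}'$ be the closure of the set of functions $\log\tau_N-c$, with $N$ neutral and $c$ constant. It is closed under addition.

Given $w\neq1$ in $\pi$, take a small unknot in $F_0\times I$, push a finger of it around $w$, and clasp the finger with the unknot. The resulting knot $K$ is null-homotopic. In the universal cover, a lift of $K$ links its translates by $w$ and $w^{-1}$ once each, with the same sign, and it links no other translate.

The first homology of the lifted exterior is the free $\mathbb{Z}[\pi]$-module on $\mu$. With a suitable framing, $\lambda=\pm(w+w^{-1})\mu$ in this module. At a representation of $\pi$, a cocycle on the exterior induces an equivariant homomorphism from this module to $\fg$. So the function in Lemma \ref{null} is
\[\ell=\pm\bigl(\Ad(w)+\Ad(w^{-1})\bigr).\]
For large $|n|$, surgery on $K$ therefore gives a neutral cylinder with
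\[\log\tau=d\log|n|\pm\frac2n\tr\Ad(w)+O(n^{-2}).\]
Stack $\lfloor s|n|\rfloor$ copies, for $s>0$, and let $n$ tend to $+\infty$ or to $-\infty$. This shows that $\mathcal{S}'$ contains every real multiple of $\tr\Ad(w)$.

Thus $\mathcal{S}'$ contains the closure $\mathcal{S}$ of $\tr\mathcal{A}$. Apply Lemma \ref{dense} to $\mathcal{S}$, using $P=\tr(j^Tj)$ with $j$ from Lemma \ref{capelli}.
\endproof

\section{Lagrangians that bound}\label{bound}

Let $L$ be a compact manifold of dimension $(g-1)d$, possibly disconnected and possibly with boundary. Let $f:L\to X^*(F)$ be a Lagrangian immersion.

A \emph{filling} of $f$ is a three-manifold $M$ with boundary $F$, together with an embedding $e:L\to X^{reg}(M)$ such that $\res\circ e=f$. If $L$ is closed, then $e(L)$ is a union of components of $X(M)$. A filling gives $L$ a torsion measure, which we normalize to have mass one.

A \emph{formal filling} of $f$ consists of a Heegaard splitting $H\cup_\Sigma W$ of a three-manifold with boundary $F$, a smooth homotopy $s_t:L\to X^*(\Sigma)$, and a smooth family of Lagrangian subbundles $E_t\subset s_t^*TX^*(\Sigma)$. They must satisfy three conditions.
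\begin{enumerate}
\item[(F1)] The map $s_0$ takes values in $\Lambda$, and $E_0=s_0^*T\Lambda$.
\item[(F2)] The map $s_1$ takes values in $C$, and $\pr\circ s_1=f$. The bundle $E_1$ is transverse to $TC$, and its \emph{reduction} $d\pr(E_1\cap TC)$ equals $df(TL)$.
\item[(F3)] Every loop in $L$ sweeps out zero symplectic area under $s$.
\end{enumerate}
The maps $s_t$ need not be isotropic or immersed, and $E_t$ need not be related to their derivatives. A filling gives a formal filling in which $s_t$ and $E_t$ are constant in $t$.

We will use a fact from linear algebra. At a point of $C$, the Lagrangian subspaces that are transverse to $TC$ and have a given reduction form a contractible manifold. Indeed, such a subspace is specified by two choices, each ranging over an affine space. First choose a lift $U\subset TC$ of the reduction. Then choose a Lagrangian complement to the image of $TC^\omega$ in $U^\omega/U$. The first choice can be made arbitrarily.

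\begin{theorem}\label{main}
Let $f:L\to X^*(F)$ be a Lagrangian immersion, and let $m$ be a smooth positive probability density on $L$. The following are equivalent.
\begin{enumerate}
\item The map $f$ is a $C^1$ limit of immersions that have fillings.
\item The map $f$ has a formal filling.
\item There are immersions $f_i$, with fillings by hyperbolic three-manifolds whose normalized torsion measures are $m_i$, such that $f_i\to f$ and $m_i\to m$ in the $C^\infty$ topology.
\end{enumerate}
\end{theorem}

The first lemma says that the existence of a formal filling is a matter of homotopy and area.

\begin{lemma}\label{transport}
Let $f_t:L\to X^*(F)$ be a homotopy between Lagrangian immersions, under which every loop sweeps out zero area. Suppose that $df_0(TL)$ and $df_1(TL)$ are joined by a family of Lagrangian subbundles of $f_t^*TX^*(F)$. If $f_0$ has a formal filling, then so does $f_1$.
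\end{lemma}

\proof
Lift $f_t$ to $C$, starting at the given $s_1$. By the contractibility above, $E_1$ extends along this lift to a family of Lagrangian subbundles that are transverse to $TC$ and have the given reductions. Concatenate this with the formal filling. No area is added, since $\omega|_C=\pr^*\omega$.
\endproof

The main work is to make a formal filling geometric. Extra handles provide the room to do this.

\begin{lemma}\label{stabilize}
If $f$ has a formal filling, then it has one with the following further properties, for all $t$.
\begin{enumerate}
\item[(a)] The map $s_t$ takes values in $X^\circ(\Sigma)$, and it projects to an embedding in $X^\circ(\Sigma)/\Gamma$.
\item[(b)] The form $s_t^*\omega$ is zero, and the one-form $\omega(\partial_ts_t,ds_t(\cdot))$ is exact.
\item[(c)] The bundle $E_t$ contains $ds_t(TL)$.
\end{enumerate}
\end{lemma}

Here $\Gamma$ is the group associated with $\Sigma$.

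\proof
Take the connected sum of $\Sigma$ with $k$ tori, with standard generators $a_j,b_j$. Extend $H$ and $W$ so that each $b_j$ bounds a disk on both sides. This adds $k$ copies of $S^1\times S^2$ to the three-manifold. We mark the new objects with primes.

First extend $s_t$ by the trivial representation on the new handles. The tangent space gains a symplectic summand $\fg_a^k\oplus\fg_b^k$, which records the values of cocycles on the $a_j$ and the $b_j$. We have
\begin{equation}\label{split}
T\Lambda'=T\Lambda\oplus\fg_a^k,\qquad TC'=TC\oplus\fg_a^k .
\end{equation}
Add to $E_t$ the subbundle obtained by rotating $\fg_a^k$ toward $\fg_b^k$ through the angle $\pi t/2$. The result is a formal filling.

Next we give the handles holonomy. Cover $L$ by finitely many coordinate balls or half-balls $U$. Over each $U\times[0,1]$, fix a lift of $s$ to $R(\Sigma)$. To the $j$th handle assign one of these charts, a vector $\eta_j\in\fg$, and real functions $\alpha_j,\beta_j$ supported in $U\times[0,1]$. We require that $\beta_j$ vanish at $t=0$ and $t=1$. Extend the lifted representation by
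\[a_j\mapsto\exp(\alpha_j\eta_j),\qquad b_j\mapsto\exp(\beta_j\eta_j).\]
At each point, two lifts differ by a unique element of $G/Z$. So these prescriptions combine into a homotopy $s'$ with values in $X^*(\Sigma')$. It starts in $\Lambda'$, and it ends in $C'$ over $f$. The new representations factor through the wedge of $\Sigma$ and the tori, and the cup product is a sum over the summands. Hence, on $L\times[0,1]$,
\begin{equation}\label{sum}
s'^*\omega=s^*\omega+\sum_j|\eta_j|^2\,d\alpha_j\wedge d\beta_j .
\end{equation}

We use three collections of handles. In the first two, $\beta_j=0$, so they add nothing to (\ref{sum}). Choose bump functions $\chi_U\ge0$ in the charts, such that the interiors of the sets $\{\chi_U=1\}$ cover $L$.

The first collection has two handles for each chart. For these, $\alpha_j=\chi_U$, and the two elements $\exp\eta_j$ generate a dense subgroup of $G$. This makes every representation dense.

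In the second collection, $\eta_j$ is a unit vector. The functions $\alpha_j$ are $\epsilon\chi_U$ and $\epsilon\chi_Ux$, where $x$ runs through a system of positive coordinates on $U$. For small $\epsilon$, the $\Gamma$-invariant function $\tr\Ad(a_j)$ determines $\alpha_j$, and it does so smoothly where $\alpha_j>0$. These functions separate the points and the tangent vectors of $L$. This gives (a).

For the third collection, put
\[\vartheta_t=\int_0^t\omega(\partial_\tau s_\tau,ds_\tau(\cdot))\,d\tau .\]
Then $d\vartheta_t=s_t^*\omega$, because $s_0$ is isotropic. By (F3), $\vartheta_1=dh$ for some function $h$ on $L$. Using a partition of unity, write
\[\vartheta_t-t\,dh=\sum_j\beta_j\,d\alpha_j ,\]
where each pair of functions is supported in a chart, $\alpha_j$ is independent of $t$, and $\beta_j$ vanishes at $t=0$ and $t=1$. Use these functions, with unit vectors $\eta_j$. By (\ref{sum}),
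\[s_t'^*\omega=d\vartheta_t-d\sum_j\beta_j\,d\alpha_j=0,\qquad
\omega(\partial_ts'_t,ds'_t(\cdot))=\dot\vartheta_t-\sum_j\dot\beta_j\,d\alpha_j=dh .\]
This gives (b), and it also gives (F3).

Scaling all the $\alpha_j$ and $\beta_j$ by a parameter in $[0,1]$ deforms the trivial extension to $s'$. Throughout the deformation, the ends stay in $\Lambda'$ and in $C'$ over $f$. By homotopy lifting and the contractibility above, the subbundles can be carried along so that (F1) and (F2) persist. We can also arrange that $E'_1\supset ds'_1(TL)$. The inclusion $E'_0\supset ds'_0(TL)$ is automatic.

Put $l=\dim L$. By adding trivial handles, we may assume that the rank $k'$ of $E'_t$ is at least $2l+2$. The manifold of injections $\mathbb{R}^l\to\mathbb{R}^{k'}$ is $(k'-l-1)$-connected. So $ds'_0$ and $ds'_1$ are joined by a family of injections $\iota_t:TL\to E'_t$. The manifold of isotropic injections $\mathbb{R}^l\to\mathbb{C}^{k'}$ is homotopy equivalent to $U(k')/U(k'-l)$, which is $2(k'-l)$-connected. So $\iota_t$ is homotopic to $ds'_t$ through isotropic injections, relative to $t=0$ and $t=1$. Lift this homotopy to the bundle of pairs consisting of an isotropic injection and a Lagrangian subspace containing its image. This deforms $E'_t$, relative to the ends, until (c) holds.
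\endproof

\begin{lemma}\label{extend}
Given a formal filling as in Lemma \ref{stabilize}, there is a $\Gamma$-invariant Hamiltonian with compact support in $X^\circ(\Sigma)$ whose flow satisfies $\phi_t\circ s_0=s_t$ and $d\phi_t(E_0)=E_t$.
\end{lemma}

\proof
By (a), it suffices to construct the Hamiltonian on the symplectic manifold $X^\circ(\Sigma)/\Gamma$. By (b), there are compactly supported functions whose differentials along $s_t(L)$ are $\omega(\partial_ts_t,\cdot)$. Their flow $\psi_t$ satisfies $\psi_t\circ s_0=s_t$.

Identify $L$ with $s_0(L)$. By (c), the bundles $d\psi_t^{-1}(E_t)$ contain $TL$. So they are determined by a path of Lagrangian subbundles of the symplectic bundle $TL^\omega/TL$. This path is induced by a path of symplectic bundle automorphisms that starts at the identity. That path in turn is generated by a family of fiberwise quadratic forms $Q_t$.

Choose compactly supported functions that vanish to first order along $L$, and whose Hessians induce $Q_t$. Their flow $\psi'_t$ fixes $L$ and carries $E_0$ to $d\psi_t^{-1}(E_t)$. Take $\phi_t=\psi_t\psi'_t$.
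\endproof

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (3) implies (1).

Assume (1), with $f_i\to f$. For large $i$, join $f_i$ to $f$ by the short geodesic homotopy for some Riemannian metric. Both ends are isotropic, so the swept area defines a class $A_i\in H^1(L;\mathbb{R})$, and $A_i\to0$. By Proposition \ref{area}, the periods of $A_i-A_j$ lie in $\kappa\mathbb{Z}$. Hence $A_i=0$ for large $i$. The subbundles $df_i(TL)$ and $df(TL)$ are close, so they are joined by Lagrangian subbundles. Lemma \ref{transport} gives (2).

Assume (2), and apply Lemmas \ref{stabilize} and \ref{extend}. By (F1) and (F2), the Lagrangian $\phi_1(\Lambda)$ meets $C$ transversally along $s_1(L)$. The intersection has the same dimension as $L$.

Apply Theorem \ref{ham} to the surface $\Sigma$ and the map $\phi_1$. For large $i$, the Lagrangian $\Phi_{N_i}(\Lambda)$ meets $C$ transversally near $s_1(L)$. So there are embeddings
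\[e_i:L\to\Phi_{N_i}(\Lambda)\cap C\]
that converge to $s_1$ in the $C^\infty$ topology. Put $M_i=H\cup\hat N_i\cup W$. The set $\Phi_{N_i}(\Lambda)\cap C$ consists of the classes in $X(M_i)$ that are irreducible on $F$ and restrict to the component of the trivial representation on $\hat N_i$. It is therefore open in $X(M_i)$. At these representations $\hat N_i$ is a twisted homology product, so transversality and the Mayer-Vietoris sequence give $H^2(M_i;\rho)=0$. Thus $(M_i,e_i)$ is a filling of $f_i=\pr\circ e_i$, and $f_i\to f$.

We now adjust the measure. Fix a large $i$, and let $m'$ be the torsion measure of this filling. The map $e_i$ still projects to an embedding in $X^\circ(\Sigma)/\Gamma$. So $\log(m'/m)$ is the restriction to $e_i(L)$ of a function $h$ in the space $\mathcal{D}$ associated with $\Sigma$.

Insert a capped neutral cylinder $\hat N$ between $\hat N_i$ and $W$. This keeps the regular family and its boundary values. Integrating out the new generators against the new relators shows that it multiplies the torsion measure by $\tau_N^{-1}$. By Theorem \ref{torsion}, we can choose $N$ with $\log\tau_N$ as close as we like to $h$ plus a constant. The normalized measure is then as close as we like to $m$.

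Finally, make the manifold hyperbolic, as described after Lemma \ref{null}.
\end{proof}

\section{Examples and integrals of Wilson loops}

Say that a Lagrangian immersion \emph{approximately bounds} if it satisfies the equivalent conditions of Theorem \ref{main}. By Lemma \ref{transport}, this property is invariant under exact regular homotopy. In particular, it is invariant under all Hamiltonian isotopies of $X^*(F)$, with no condition of symmetry or support.

\begin{prop}\label{disk}
Every Lagrangian immersion of a closed disk into $X^*(F)$ approximately bounds.
\end{prop}

\proof
Let $H$ be a handlebody with boundary $F$, and take $W=F\times I$, so that $C=X^*(F)$. This space is connected, so the immersion is homotopic to a constant map into $\Lambda$. The Lagrangian Grassmannian is connected and the disk is contractible, so the bundles $E_t$ exist. Condition (F3) holds because every loop in the disk is null-homotopic and both ends are isotropic.
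\endproof

So near an irreducible representation, the only closed condition on the boundary values of flat connections is that they be Lagrangian. For closed $L$ there are real obstructions. A small product torus in a Darboux ball has a loop that bounds a disk of area strictly between $0$ and $\kappa$. Applying Proposition \ref{area}, with one of the two loops constant, shows that this torus does not approximately bound.

\begin{prop}\label{closed}
Let $L$ be closed. Suppose that $f$ immerses each component of $L$ in a Darboux ball of $X^*(F)$ as an exact Lagrangian whose stable Gauss map to $U/O$ is null-homotopic. Then $f$ approximately bounds.
\end{prop}

\proof
Begin with the splitting used in Proposition \ref{disk}. On each component, let $s_t$ move a constant map from $\Lambda$ to the center of the ball, and then expand radially to $f$. Exactness gives (F3).

Add $k$ handles with trivial holonomy, as in (\ref{split}). The homotopy factors through a contractible space, so the tangent bundle is trivialized along it. In this trivialization, $T\Lambda'$ and $\fg_b^k$ are constant. For large $k$, the hypothesis on the Gauss map gives a family of Lagrangian subbundles joining $T\Lambda'$ to $df(TL)\oplus\fg_b^k$. The last bundle satisfies (F2).
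\endproof

By the Gromov-Lees theorem \cite{EM}, every closed stably parallelizable $l$-manifold has an exact Lagrangian immersion in $\mathbb{C}^l$ with null-homotopic stable Gauss map. Such an immersion can be scaled to fit in any ball. So every closed, connected, stably parallelizable manifold of dimension $(g-1)d$ is a regular component of $X(M)$ for some hyperbolic $M$ with boundary $F$. Its boundary values can be placed in any nonempty open subset of $X(F)$.

\begin{cor}
Let $\nu$ be a Borel probability measure on $X(F)$. There are hyperbolic three-manifolds $M_i$ with boundary $F$, and finite unions $L_i$ of components of $X(M_i)$, each component a sphere of regular classes, whose normalized torsion measures $m_i$ satisfy
\[\lim_{i\to\infty}\int_{L_i}(h\circ\res)\,dm_i=\int_{X(F)}h\,d\nu\]
for every continuous function $h$.
\end{cor}

\proof
Convex combinations of point masses in $X^*(F)$ are weakly dense among probability measures. Given such a combination, immerse a small sphere near each point, as in Proposition \ref{closed}. Choose $m$ to give each sphere the mass of its point, and apply Theorem \ref{main}.
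\endproof

Thus averages of Wilson loops against the torsion measure of such unions of components satisfy no closed condition beyond those that hold for every probability measure.

To end with a number, take $G=SU(2)$ and $g=2$, and let $\beta$ be an essential separating simple closed curve. The shadow formula gives $\ym(\beta)=-2$ and $\ym(\emptyset)=\pi^2/6$ at $t=-1$, where a curve corresponds to the negative of its trace \cite{FK}. Take $\nu$ to be the normalized Yang-Mills measure. Then the corollary gives hyperbolic three-manifolds on which the averages of $\tr\rho(\beta)$ tend to $12/\pi^2$, while the averages of all other Wilson loops tend to their normalized shadow evaluations.

\begin{thebibliography}{99}

\bibitem{AB} M.~F. Atiyah, R. Bott, \emph{The Yang-Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983) 523--615.

\bibitem{BN} J.~W. Barrett, I. Naish-Guzman, \emph{The Ponzano-Regge model}, Classical Quantum Gravity 26 (2009) 155014.

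\bibitem{BFK} D. Bullock, C. Frohman, J. Kania-Bartoszynska, \emph{The Yang-Mills measure in the Kauffman bracket skein module}, Comment. Math. Helv. 78 (2003) 1--17.

\bibitem{CCGLS} D. Cooper, M. Culler, H. Gillet, D.~D. Long, P.~B. Shalen, \emph{Plane curves associated to character varieties of 3-manifolds}, Invent. Math. 118 (1994) 47--84.

\bibitem{DS} A. Daemi, C. Scaduto, \emph{On symplectic aspects of $SU(2)$ character varieties for punctured surfaces}, arXiv:2609.28907.

\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc. (2002).

\bibitem{Fr} D.~S. Freed, \emph{Classical Chern-Simons theory, I}, Adv. Math. 113 (1995) 237--303.

\bibitem{FK} C. Frohman, J. Kania-Bartoszynska, \emph{Shadow world evaluation of the Yang-Mills measure}, Algebr. Geom. Topol. 4 (2004) 311--332.

\bibitem{GL} S. Garoufalidis, J. Levine, \emph{Tree-level invariants of three-manifolds, Massey products and the Johnson homomorphism}, Proc. Sympos. Pure Math. 73 (2005) 173--203.

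\bibitem{Ge} T. Gelander, \emph{On deformations of $F_n$ in compact Lie groups}, Israel J. Math. 167 (2008) 15--26.

\bibitem{Gi} E. Giroux, \emph{Formes g\'en\'eratrices d'immersions lagrangiennes}, C. R. Acad. Sci. Paris S\'er. I 306 (1988) 761--764.

\bibitem{Go1} W.~M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984) 200--225.

\bibitem{Go2} W.~M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986) 263--302.

\bibitem{He} C.~M. Herald, \emph{Legendrian cobordism and Chern-Simons theory on 3-manifolds with boundary}, Comm. Anal. Geom. 2 (1994) 337--413.

\bibitem{HK} C.~M. Herald, P. Kirk, \emph{Holonomy perturbations in a cylinder, and regularity for traceless $SU(2)$ character varieties of tangles}, arXiv:1511.00308.

\bibitem{JW} L.~C. Jeffrey, J. Weitsman, \emph{Half density quantization of the moduli space of flat connections and Witten's semiclassical manifold invariants}, Topology 32 (1993) 509--529.

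\bibitem{KM} M. Kapovich, J.~J. Millson, \emph{On representation varieties of 3-manifold groups}, Geom. Topol. 21 (2017) 1931--1968.

\bibitem{KuM} Y. Kuno, G. Massuyeau, \emph{Generalized Dehn twists on surfaces and homology cylinders}, Algebr. Geom. Topol. 21 (2021) 697--754.

\bibitem{La} F. Latour, \emph{Transversales lagrangiennes, p\'eriodicit\'e de Bott et formes g\'en\'eratrices pour une immersion lagrangienne dans un cotangent}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991) 3--55.

\bibitem{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993) 115--127.

\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976) 306--381.

\bibitem{Ra} A. Ramanathan, \emph{Stable principal bundles on a compact Riemann surface}, Math. Ann. 213 (1975) 129--152.

\bibitem{Ro} L.~H. Rowen, \emph{Polynomial identities in ring theory}, Academic Press (1980).

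\bibitem{Th} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013) 424--433.

\bibitem{Thu} W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University (1979).

\bibitem{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972) 250--270.

\bibitem{Wi1} E. Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. 121 (1989) 351--399.

\bibitem{Wi2} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991) 153--209.

\bibitem{Ze} R. Zentner, \emph{Integer homology 3-spheres admit irreducible representations in $SL(2,\mathbb{C})$}, Duke Math. J. 167 (2018) 1643--1712.

\end{thebibliography}

\end{document}
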